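\documentclass[12pt]{amsart}

\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\End}{End}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}

\begin{document}

\title{Grand Orbits of Endomorphisms of Projective Space}
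\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a positive proportion of the endomorphisms of $\bP^N$ of any degree $d\geq 3$ over any number field, every proper subvariety meets every grand orbit in a finite set, and we bound the size of this set uniformly. This is a dynamical analogue of the Mordell-Lang theorem with division points. The proof compares the Galois action on backward orbits with the degrees of the iterates on subvarieties. We also prove the Dynamical Mordell-Lang Conjecture for a positive proportion of the endomorphisms of $\bP^N$ of any degree $d\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K\subset\bC$ and integers $N,d\geq 2$. An endomorphism $f$ of $\bP^N_K$ of degree $d$ is given by a tuple $F=(F_0,\dots,F_N)$ of forms of degree $d$ over $\cO_K$ with no common zero. All tuples of forms of degree $d$ over $\cO_K$ make up a lattice, and the \emph{density} of a set of endomorphisms is the limiting proportion of tuples in a large ball which define a member of the set. The \emph{grand orbit} of $x\in\bP^N(\bC)$ is
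\[\GO_f(x):=\{z\in\bP^N(\bC): f^m(z)=f^n(x)\text{ for some }m,n\geq 0\},\]
the union of the backward orbits of all the iterates of $x$. We prove that for a positive proportion of maps, every infinite subset of every grand orbit is Zariski dense.

\begin{theorem}\label{thm:main}
Let $d\geq 3$. There is a set $\cH$ of degree $d$ endomorphisms of $\bP^N_K$, of positive density, such that the following hold for every $f\in\cH$.
\begin{enumerate}[(i)]
\item For every $x\in\bP^N(\bC)$ and every closed subvariety $V\subsetneq\bP^N_\bC$, the set $V\cap\GO_f(x)$ is finite.
\item If $V$ is a hypersurface of degree at most $e$, and $V$ and $x$ are defined over an extension of $K$ of degree at most $D$, then $|V\cap\GO_f(x)|$ is bounded in terms of $f$, $e$ and $D$ alone.
\end{enumerate}
\end{theorem}

In the analogy with semiabelian varieties, a forward orbit corresponds to a cyclic group and a grand orbit to its group of division points. Theorem \ref{thm:main} is thus a counterpart of the rank one case of McQuillan's theorem \cite{McQ}. In general the points of a grand orbit have neither bounded degree nor bounded height.

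The set $\cH$ is cut out by two explicit congruence conditions, called (A) and (B), which are stated in Section \ref{section:conditions}. Under (A), a point $z$ far out in a backward orbit has many Galois conjugates with the same image under a fixed iterate of $f$. Some subvariety must then be mapped with very large degree, and we show that (B) forbids this.

\begin{theorem}\label{thm:degree}
Let $d\geq 3$ and suppose $f$ satisfies {\rm(B)}. Let $V\subsetneq\bP^N$ be an irreducible subvariety over an algebraically closed field containing $K$. Then the degree of $f^n:V\to f^n(V)$ is bounded as $n\to\infty$.
\end{theorem}

The forward part of Theorem \ref{thm:main} is a case of the following conjecture, for which \cite{BGTbook} is a general reference.

\begin{conjecture}[Dynamical Mordell-Lang Conjecture, \cite{GT}]\label{conj:DML}
If $f$ is an endomorphism of a complex quasiprojective variety $X$, then for each $x\in X(\bC)$ and each closed subvariety $V$, the set $\{n\geq 0:f^n(x)\in V\}$ consists of finitely many arithmetic progressions together with a finite set.
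\end{conjecture}

This part needs only condition (A), and it includes quadratic maps.

\begin{theorem}\label{thm:DML}
For all $N,d\geq 2$, Conjecture \ref{conj:DML} holds, for all complex points and subvarieties, for a set of degree $d$ endomorphisms of $\bP^N_K$ of positive density.
\end{theorem}

\begin{remark}\label{rem:density}
Given $\epsilon>0$, there is a finite extension of $K$ over which the sets in Theorems \ref{thm:main} and \ref{thm:DML} have density greater than $1-\epsilon$. We do not obtain density one over any fixed field, we do not prove Theorem \ref{thm:main} for $d=2$, and our proof gives no explicit value for the bound in (ii).
\end{remark}

The closest earlier result is due to Fakhruddin \cite{Fak}, who showed that every infinite subset of a forward orbit of a generic endomorphism of $\bP^N$ is Zariski dense. A generic map has algebraically independent coefficients, so this says nothing about maps over number fields. Juul \cite{Juul} used Galois groups of backward orbits to prove Conjecture \ref{conj:DML} for a Zariski dense set of split polynomial maps over $K$, and pointed out that the heuristics of \cite{BGH} weigh against that approach for non-split maps in dimension greater than $4$. Our theorems concern non-split maps in every dimension. They are consistent with those heuristics, because we prescribe the reduction at one prime instead of searching for a suitable prime. Conjecture \ref{conj:DML} is also known for \'etale maps \cite{BGT} and for endomorphisms of $\mathbb A^2_{\overline\bQ}$ \cite{Xie17}, among other cases. Schmidt \cite{Sch} studied subvarieties meeting grand orbits and proved results for plane curves under split polynomial maps; see \cite{GO,SY} for recent work on products of projective lines. Backward orbits for lifts of Frobenius are treated in \cite{Xie18}, and the Manin-Mumford problem for general endomorphisms in \cite{GaT}.

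Several of our tools are borrowed. Forward orbits are handled by the $p$-adic interpolation method of Bell, Ghioca and Tucker \cite{BGT}, in the form given by Poonen \cite{Poo}. Condition (A) uses symmetric products of Latt\`es maps (see \cite{GHK}), and our use of Frobenius on division points follows Boxall \cite{Box}. Lemma \ref{lemma:attractor} is in the spirit of the nonalgebraic attractor of Jonsson and Weickert \cite{JW}, and the first step of Proposition \ref{prop:independence} adapts the classical arguments of Artin and of Kolchin-Ostrowski. The main new step is to expand the deck transformations of the iterates of a perturbed power map in lacunary series, and to show that enough of these series are algebraically independent.

We state the two congruence conditions in Section \ref{section:conditions} and prove the local results needed for (B) in Section \ref{section:preliminaries}. Section \ref{section:proof} contains the proof of Theorem \ref{thm:degree}. In Section \ref{section:application} we study forward and backward orbits under (A) and deduce Theorems \ref{thm:DML} and \ref{thm:main}.

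\section{Two Congruence Conditions}\label{section:conditions}

Choose an elliptic curve with complex multiplication by $\bZ[\sqrt{-d}]$, defined with its endomorphisms over a number field. Reducing at a degree one prime of good reduction not dividing $2d$, we get a prime $p\nmid 2d$, an elliptic curve $E/\bF_p$, and an \'etale endomorphism $\phi$ of $E$ over $\bF_p$ with $\phi^2=[-d]$. It induces a map $g$ of degree $d$ on $E/\{\pm1\}=\bP^1$. Let $\bar f$ be the endomorphism of $\mathrm{Sym}^N\bP^1=\bP^N$ induced by $g$, and let
\[\pi:E^N\to(\bP^1)^N\to\bP^N\]
be the natural map. It has degree $c:=2^NN!$, and its fibers are the orbits of the group of signed permutations. Letting $\phi$ act diagonally on $E^N$, we have
\[\bar f\circ\pi=\pi\circ\phi,\qquad \bar f^2\circ\pi=\pi\circ[d].\]
In particular $\bar f$ is given by a tuple $F^A$ of forms of degree $d$ over $\bF_p$.

\begin{lemma}\label{lemma:lattes}
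Every iterate of $\bar f$ has multiplicity at most $c$ at every point, and $\bar f$ is \'etale at every periodic point.
\end{lemma}

\begin{proof}
Finite maps of smooth varieties of the same dimension are flat, so multiplicities multiply. As $\phi$ is \'etale,
\[\mult_{\pi(P)}(\bar f^n)\cdot\mult_P(\pi)=\mult_{\phi^n(P)}(\pi)\leq c.\]
If $\bar f^n$ fixes $\pi(P)$, then $P$ and $\phi^n(P)$ differ by a signed permutation. The two multiplicities of $\pi$ then agree, so $\mult_{\pi(P)}(\bar f^n)=1$.
\end{proof}

Now suppose $d\geq 3$. Fix a prime $q>\max\{p,(N+1)^{d-1}\}$, and put $w=(N+1)^2$ and $a_i=i+1$ for $0\leq i\leq N$. Then $q>d$, and the elements $a_i^{d-1}$ of $\bF_q$ are nonzero and distinct. Define
\begin{align*}
G&=\sum_{i,l=0}^N q^{(N+1)i+l}\,x_i^{d-1}x_l,\\
F^B_i&=x_i^d+\sum_{l=0}^N q^{w+l}\left(x_i^{d-1}x_l+a_i\,x_ix_l^{d-1}\right)+q^{2w}G.
\end{align*}
Our conditions on a tuple $F$ defining $f$ are the following.
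\begin{itemize}
\item[(A)] $F\equiv F^A\pmod\fp$ for some prime $\fp$ of $K$ above $p$.
\item[(B)] $F\equiv F^B\pmod{q^{3w}\cO_{K_\fq}}$ for some prime $\fq$ of $K$ above $q$.
\end{itemize}
Each implies that $F$ defines an endomorphism with good reduction at the prime in question. We let $\cH$ be the set of maps satisfying both.

For fixed $\fp$ and $\fq$, the two conditions describe residue classes to coprime moduli, of densities $\alpha,\beta>0$, say. So $\cH$ has density at least $\alpha\beta$. For every $n$ there is an extension of $K$ of degree $n$ in which $\fp$ and $\fq$ split completely. Over it, the Chinese remainder theorem gives density at least $1-(1-\alpha)^n$ for (A), and at least $(1-(1-\alpha)^n)(1-(1-\beta)^n)$ for both conditions. This proves the first assertion of Remark \ref{rem:density}.

\section{Preliminary Results}\label{section:preliminaries}

In this section and the next, $d\geq 3$ and $f$ satisfies (B) at $\fq$. Let $C$ be an algebraic closure of $K_\fq$, and let $\Omega$ be an algebraically closed field with an absolute value extending that of $C$. Write $k$ for the residue field of $\Omega$ and $\bar y$ for the reduction of $y$. Congruences are taken in the valuation ring of $\Omega$, and products and powers of vectors are taken coordinatewise. The reduction of $F$ is the map $y\mapsto y^d$.

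We first consider points near the coordinate hyperplanes.

\begin{lemma}\label{lemma:attractor}
Let $\emptyset\neq I\subsetneq\{0,\dots,N\}$. Let $\cA_I\subset\bP^N(\Omega)$ be the set of points having coordinates with $|y_i|\leq|q|^{2w}$ for $i\in I$ and $|y_i|=1$ for $i\notin I$.
\begin{enumerate}[(i)]
\item If $\{i:\bar y_i=0\}=I$, then $f^n(y)\in\cA_I$ for all large $n$.
\item The map $f$ sends $\cA_I$ injectively into itself.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F_i=x_iR_i+q^{2w}G_i$, where $G_i\equiv G\pmod{q^w}$ and
\[R_i=x_i^{d-1}+\sum_l q^{w+l}\left(x_i^{d-2}x_l+a_ix_l^{d-1}\right).\]
For an integral vector $y$ we have $|F_i(y)|\leq\max\{|y_i|^2,|q|^w|y_i|,|q|^{2w}\}$, and $|F_i(y)|=1$ if $|y_i|=1$. This gives (i) and $f(\cA_I)\subseteq\cA_I$. If $y\in\cA_I$ and $l_0$ is the least index outside $I$, then
\begin{equation}\label{eq:R}
|R_i(y)|=|q|^{w+l_0}>|q|^{2w}\qquad(i\in I).
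\end{equation}

Suppose $y,y'\in\cA_I$ have the same image, and scale $y'$ by a unit so that $F(y)=F(y')$. For $i\notin I$ we get $y_i'\equiv\zeta_iy_i\pmod{q^w}$ with $\zeta_i^d=1$. For $i\in I$ we have $F_i(y)\equiv q^{2w}G(y)\pmod{q^{3w}}$, and likewise for $y'$. Hence
\[0\equiv G(y')-G(y)\equiv\sum_{i,l\notin I}q^{(N+1)i+l}\left(\zeta_l/\zeta_i-1\right)y_i^{d-1}y_l\pmod{q^w}.\]
The exponents of $q$ in the sum are distinct and less than $w$, and each $\zeta_l/\zeta_i-1$ is zero or a unit. So the $\zeta_i$ are all equal, and after scaling $y'$ by a $d$-th root of unity we may assume $\bar y=\bar y'$.

Let $\delta=\max_i|y_i-y_i'|$, and let $i$ attain the maximum. If $i\notin I$, then $|F_i(y)-F_i(y')|=|y_i^d-(y_i')^d|=\delta$. If $i\in I$, then
\[F_i(y)-F_i(y')=(y_i-y_i')R_i(y)+y_i'\left(R_i(y)-R_i(y')\right)+q^{2w}\left(G_i(y)-G_i(y')\right)\]
has absolute value $|q|^{w+l_0}\delta$ by \eqref{eq:R}. In both cases $\delta=0$.
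\end{proof}

Next we consider vectors $z\in\Omega^{N+1}$ whose coordinates are all units. Let $\mu$ be the group of $h\in(C^\times)^{N+1}$ with $h^{d^n}=1$ for some $n$. We identify $\mu$ with its reduction. Since $q\nmid d$, Hensel's lemma gives for each $h\in\mu$ a unique vector $\tau_hz$ with reduction $h\bar z$ such that $F^n(\tau_hz)=F^n(z)$ for all large $n$. By uniqueness, this is an action of $\mu$, and it commutes with scaling by units and with isometric $C$-automorphisms of $\Omega$. Put
\[\psi_i(T)=T+a_iT^{d-1},\qquad\varphi_i(y)=\sum_{l=0}^Nq^{w+l}\psi_i(y_l/y_i).\]

\begin{lemma}\label{lemma:deck}
For $h\in\mu$ and $0\leq i\leq N$,
\[(\tau_hz)_i\equiv h_iz_i\Big(1-\frac1d\sum_{j\geq0}d^{-j}\big[\varphi_i((hz)^{d^j})-\varphi_i(z^{d^j})\big]\Big)\pmod{q^{2w}},\]
where only finitely many terms of the sum are nonzero.
\end{lemma}

\begin{proof}
Let $y$ have unit coordinates. Then $F_i(y)\equiv y_i^d(1+\varphi_i(y))\pmod{q^{2w}}$. Here $\varphi_i(y)$ is divisible by $q^w$, and its class modulo $q^{2w}$ depends only on $y$ modulo $q^w$. By induction on $n$,
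\[F^n(y)_i\equiv y_i^{d^n}\Big(1+\sum_{j<n}d^{n-1-j}\varphi_i(y^{d^j})\Big)\pmod{q^{2w}}.\]
Write $(\tau_hz)_i=h_iz_i(1+\eta_i)$ with $|\eta_i|<1$, and apply this formula to both sides of $F^n(\tau_hz)=F^n(z)$, where $h^{d^n}=1$. Modulo $q^w$ we find $\eta_i\equiv0$. Modulo $q^{2w}$ we then find
\[d^n\eta_i+\sum_{j<n}d^{n-1-j}\big[\varphi_i((hz)^{d^j})-\varphi_i(z^{d^j})\big]\equiv0.\qedhere\]
\end{proof}

We now study sums of this shape in characteristic $q$. Let $B$ be a torus over $k$. A \emph{monomial} is a function $m=\beta t^\kappa$, where $\beta\in k^\times$ and $t^\kappa$ is a nontrivial character of $B$. It has a nonzero class $[m]$ in the $\bQ$-vector space $k[B]^\times\otimes\bQ$. The \emph{ray} of $m$ is $\bQ_{>0}[m]$, and we call $m$ and $m'$ \emph{linked} if $[m']=d^e[m]$ for some $e\in\bZ$.

We work with formal, possibly infinite, $k$-linear combinations of characters, and write $U\sim0$ if $U$ has only finitely many nonzero terms. Translation by a point of $B$ and raising to the power $q$ are applied to such sums term by term. Set
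\[\Theta(m)=\sum_{j\geq0}d^{-j}m^{d^j}.\]

\begin{lemma}\label{lemma:linked}
If a finite sum $\sum_\nu c_\nu\Theta(m_\nu)$ with $c_\nu\in k$ is $\sim0$, then so is its partial sum over each class of linked monomials.
\end{lemma}

\begin{proof}
Write $m_\nu=\beta_\nu t^{\kappa_\nu}$. Two of the series have no character in common unless their exponents $\kappa_\nu$ differ by a factor in $d^\bZ$. Using this and the identity $\Theta(m)=m+d^{-1}\Theta(m^d)$, we reduce to the case where all the $\kappa_\nu$ are equal. Then $m_\nu$ and $m_{\nu'}$ are linked exactly when $\beta_\nu/\beta_{\nu'}$ is a root of unity. The hypothesis says that $s(n):=\sum c_\nu\beta_\nu^n$ vanishes at $n=d^j$ for all large $j$.

Let $\fm$ be a maximal ideal of the Noetherian domain $R=\bF_q[c_\nu,\beta_\nu^{\pm1}]$, and let $M=|(R/\fm)^\times|$. The class of $s(n)$ modulo $\fm^l$ depends only on $n$ modulo $Mq^l$. Choose $e\geq1$ such that $d^e\equiv1\pmod q$ and $d^{j+e}\equiv d^j\pmod M$ for all large $j$. The powers of $d^e$ are dense in $1+q^b\bZ_q$ for some $b\geq1$.

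Fix a large $j$. Any $n\equiv d^j\pmod{Mq^b}$ is congruent modulo $Mq^l$ to some $d^{j+ei}$ with $i\geq0$, for every $l$. Thus $s(n)\in\bigcap_l\fm^l=0$ for all such $n$. By the Vandermonde determinant, $\sum c_\nu\beta_\nu^{d^j}$ vanishes when summed over the $\nu$ with a given value of $\beta_\nu^{Mq^b}$. Each class of linked monomials is a union of such sets.
\end{proof}

\begin{proposition}\label{prop:independence}
Let $H\subset B(k)$ be a Zariski dense subgroup, each element of which is killed by a power of $d$. Let $S\subseteq\{0,\dots,N\}$, and let $m_i$ for $i\in S$ be monomials, no three of which have the same ray. For $h\in H$ put
\[u_i(h)=\sum_{j\geq0}d^{-j}\big[\psi_i(m_i(h)^{d^j})-\psi_i(m_i(1)^{d^j})\big].\]
Then no nonzero $Q\in k[B][X_i:i\in S]$ satisfies $Q(h,u(h))=0$ for all $h\in H$.
\end{proposition}

\begin{proof}
Suppose there is such a $Q$. We first produce an additive relation. Put
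\[U_i=\Theta(m_i)+a_i\Theta(m_i^{d-1}),\qquad\Delta_h(t)=U(ht)-U(t)\in k[B]^S,\]
so that $u(h)=\Delta_h(1)$. The substitutions $g_h:(t,X)\mapsto(ht,X+\Delta_h(t))$ permute the points $(h',u(h'))$. Hence they preserve the ideal of $k(B)[X]$ generated by the polynomials vanishing at these points. This ideal is nonzero, and it is proper because $H$ is dense. Fix a graded monomial order on $k(B)[X]$. A monic element of the ideal with least leading monomial is fixed by every $g_h$, since $g_h$ preserves its leading term.

Thus there are invariant polynomials of positive degree in $X$. Let $Q$ now denote one of least positive degree, and write
\[Q(t,X+Y)=Q(t,X)+\sum_{\mathbf a\neq0}Q_{\mathbf a}(t,X)Y^{\mathbf a}.\]
Each $Q_{\mathbf a}$ is invariant and of smaller degree, so it lies in $k(B)^H=k$. It follows that $Q=Q_0(t)+\lambda(X)$, where $Q_0\in k(B)$ and $\lambda=\sum_{i,s}\lambda_{is}X_i^{q^s}$ is a nonzero additive polynomial over $k$. Invariance gives
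\[Q_0(ht)-Q_0(t)=-\lambda(\Delta_h(t))\in k[B].\]
The polar divisor of $Q_0$ on $B$ is therefore stable under $H$, hence empty, and $Q_0\in k[B]$. The formal sum $Q_0+\lambda(U)$ is invariant under $H$, hence constant. Since $a_i,d\in\bF_q$, we conclude that
\begin{equation}\label{eq:relation}
\sum_{i,s}\lambda_{is}\left[\Theta\big(m_i^{q^s}\big)+a_i\Theta\big(m_i^{(d-1)q^s}\big)\right]\sim0.
\end{equation}

We now show that \eqref{eq:relation} is impossible. Discard the terms with $\lambda_{is}=0$. By Lemma \ref{lemma:linked}, the monomial in each remaining series is linked to that in another one. The integers $d$, $d-1$ and $q$ are multiplicatively independent, so two of these monomials with the same index $i$ are never linked. Fix $\lambda_{is}\neq0$ and put $m=m_i^{q^s}$. There must be an index $i'\neq i$ with the same ray as $i$, and it is unique. Each of $m$ and $m^{d-1}$ is then linked to exactly one other monomial in \eqref{eq:relation}, which has index $i'$. Comparing exponents of $d-1$ and $q$, we see that these two partners are $m'=m_{i'}^{q^{s'}}$ and $(m')^{d-1}$ for a single $s'$.

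By symmetry we may assume $m'=\xi m^{d^e}$, with $e\geq0$ and $\xi$ a root of unity. Applying Lemma \ref{lemma:linked} to the two pairs gives, for all large $j$,
\[\lambda_{is}d^{-e}+\lambda_{i's'}\xi^{d^j}=0,\qquad a_i\lambda_{is}d^{-e}+a_{i'}\lambda_{i's'}\xi^{(d-1)d^j}=0.\]
By the first equation, $\omega=\xi^{d^j}$ is independent of $j$, so $\omega^{d-1}=1$. The second then gives $a_i\omega=a_{i'}$. Hence $a_i^{d-1}=a_{i'}^{d-1}$ in $\bF_q$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:degree}}\label{section:proof}

The variety $V$ is defined over a finitely generated extension of $K$, which can be embedded in $C$ over $K$. So we may assume $V$ is defined over $C$. We may also assume that $r:=\dim V$ satisfies $1\leq r\leq N-1$.

The reduction $\bar V$ has dimension $r$. Choose integral linear forms $\ell_0,\dots,\ell_r$ with no common zero on $\bar V$. They define finite maps $\ell:V\to\bP^r$ and $\bar V\to\bP^r$. Let $\Omega$ be an algebraic closure of $C(V)$, with an absolute value extending the Gauss norm in the variables $\ell_i/\ell_0$. Let $z\in V(\Omega)$ be the generic point. The coordinate ratios of $\bar z$ generate a field of transcendence degree $r$ over $\bF_q$. Put
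\[\Sigma=\{z'\in V(\Omega):f^n(z')=f^n(z)\text{ for some }n\}.\]
The degree of $f^n$ on $V$ is the number of $z'\in V(\Omega)$ with $f^n(z')=f^n(z)$, so we must show that $\Sigma$ is finite. Let $\mathcal D$ be the group of isometric $C$-automorphisms of $\Omega$.

\begin{lemma}\label{lemma:orbits}
The set $\Sigma$ meets only finitely many $\mathcal D$-orbits.
\end{lemma}

\begin{proof}
If $z'\in\Sigma$, then $\bar z'=h\bar z$ for some $h\in\mu$. So $\bar z'$, and hence its image under the finite map $\bar V\to\bP^r$, has transcendence degree $r$. It follows that $z'$ is a generic point of $V$, and that the absolute value it induces on $C(V)$ extends the Gauss norm. There are at most $\deg\ell$ such extensions. If $z'$ and $z''$ induce the same one, the isomorphism $C(z')\to C(z'')$ is isometric. It extends to an element of $\mathcal D$, because $\Omega$ is an algebraic closure of both fields and all extensions of an absolute value to an algebraic closure are conjugate.
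\end{proof}

\begin{proposition}\label{prop:boundary}
If some coordinate of $\bar z$ is zero, then $\Sigma$ is finite.
\end{proposition}

\begin{proof}
The set $I=\{i:\bar z_i'=0\}$ is the same for all $z'\in\Sigma$. Each $z'$ eventually enters $\cA_I$ by Lemma \ref{lemma:attractor}(i), at a time depending only on its $\mathcal D$-orbit. By Lemma \ref{lemma:orbits}, $f^n(\Sigma)\subseteq\cA_I$ for some $n$. Then Lemma \ref{lemma:attractor}(ii) gives $\Sigma\subseteq f^{-n}(f^n(z))$.
\end{proof}

\begin{proposition}\label{prop:torus}
If no coordinate of $\bar z$ is zero, then $\Sigma$ is finite.
\end{proposition}

\begin{proof}
Represent $z$ by a vector with unit coordinates. Every point of $\Sigma$ is represented by $\tau_hz$ for some $h\in\mu$. The actions of $\mu$ and $\mathcal D$ commute, so
\[H=\{h\in\mu:\tau_hz\in\mathcal Dz\text{ in }\bP^N(\Omega)\}\]
is a subgroup, and $h'/h\in H$ whenever $\tau_hz$ and $\tau_{h'}z$ lie in the same $\mathcal D$-orbit. By Lemma \ref{lemma:orbits}, $\Sigma$ is covered by finitely many $H$-orbits. Also $\tau_hz\in V$ for all $h\in H$.

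Suppose $\Sigma$ is infinite. Scalar vectors act trivially, so $H$ is infinite modulo scalars. Let $B$ be the identity component of the Zariski closure of $H$ in $\mathbb G_{m,k}^{N+1}$, and replace $H$ by its finite index subgroup $H\cap B$, which is dense in $B$. The coordinate characters $t_0,\dots,t_N$ of $B$ are not all equal. Let $\nu(i)$ be the least $l$ with $t_l\neq t_i$, and define the monomial
\[m_i=\frac{\bar z_{\nu(i)}\,t_{\nu(i)}}{\bar z_i\,t_i}.\]
For $h\in H$, the terms of $\varphi_i$ with $l<\nu(i)$ cancel in Lemma \ref{lemma:deck}. Since $w+\nu(i)<2w$, we get
\begin{equation}\label{eq:expansion}
(\tau_hz)_i=h_iz_i\left(1-d^{-1}q^{w+\nu(i)}\tilde u_i(h)\right),
\end{equation}
where $\tilde u_i(h)$ is integral and reduces to the sum $u_i(h)$ of Proposition \ref{prop:independence}.

We claim there is a set $S$ of $r+2$ indices such that no three of the $m_i$ with $i\in S$ have the same ray. Put $b=\nu(0)$. Then $\nu(i)=0$ if $t_i\neq t_0$, and $\nu(i)=b$ otherwise. In particular $m_b=m_0^{-1}$, and the group generated by the values $m_i(1)$ contains every $\bar z_i/\bar z_0$. These ratios have transcendence degree $r$, so the classes $[m_i]$ span a space of dimension at least $r$. Choose $r$ indices, including $0$, with independent classes. Adding $b$ gives $r+1$ indices with distinct rays. Since $r+1\leq N$, we can add one more index, and the claim follows.

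The affine cone over $V$ has dimension $r+1$, so some nonzero polynomial $P$ in the variables $x_i$, $i\in S$, vanishes on it. Substitute
\[x_i=t_iz_i\left(1-d^{-1}q^{w+\nu(i)}X_i\right).\]
The result is a polynomial in the $X_i$ whose coefficients are $\Omega$-linear combinations of characters of $B$. It is nonzero, as one sees by setting $t=1$. By \eqref{eq:expansion} it vanishes at $(h,\tilde u(h))$ for all $h\in H$. Scale it so that its largest coefficient in $\Omega$ is a unit, and reduce. This gives a nonzero element of $k[B][X_i:i\in S]$ vanishing at every $(h,u(h))$, contrary to Proposition \ref{prop:independence}.
\end{proof}

Propositions \ref{prop:boundary} and \ref{prop:torus} prove Theorem \ref{thm:degree}. We will use it through two corollaries.

\begin{corollary}\label{cor:periodic}
If $Z\subsetneq\bP^N$ is closed and $f^s(Z)=Z$ for some $s\geq1$, then $Z$ is finite.
\end{corollary}

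\begin{proof}
A component of $Z$ of maximal dimension $r$ is fixed by some $f^n$. By the projection formula, $f^{nj}$ has degree $d^{njr}$ on it. Hence $r=0$.
\end{proof}

\begin{corollary}\label{cor:fields}
Let $M$ be a field containing $K$, and let $z$ be a point of $\bP^N$ over an extension of $M$ such that $M(z)/M$ has transcendence degree less than $N$. Then $[M(z):M(f^n(z))]$ is bounded as $n\to\infty$.
\end{corollary}

\begin{proof}
Over some finite extension $M'$ of $M$, the point $z$ is the generic point of a geometrically irreducible $V\subsetneq\bP^N$. The degree in question is at most $[M':M]$ times the degree of $f^n$ on $V$.
\end{proof}

\section{Backward Orbits and the Dynamical Mordell-Lang Conjecture}\label{section:application}

In this section $d\geq2$ and $f$ satisfies (A) at $\fp$. Let $L$ be a finite extension of $K_\fp$, with ring of integers $\cO$; from now on $k$ denotes its residue field. Put
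\begin{align*}
\Pi&=\{z\in\bP^N(\bar L):\bar z\text{ is periodic for }\bar f\},\qquad\Pi(L)=\Pi\cap\bP^N(L),\\
\Gamma&=\{z\in\bP^N(\bar L):f^n(z)\in\bP^N(L)\text{ for some }n\}.
\end{align*}
The map $f^n$ is finite and flat over $\cO$. So the number of points of $f^{-n}(f^n(z))$ with the same reduction as $z$, counted with multiplicity, is $\mult_{\bar z}(\bar f^n)$. By Lemma \ref{lemma:lattes}, $f$ therefore restricts to a bijection of $\Pi$, and we write $f^n$ with $n\in\bZ$ for the powers of this bijection. It commutes with the Galois action, so $\Pi\cap\Gamma=\Pi(L)$. Since $k$ is finite, every point of $\bP^N(L)$ has an iterate in $\Pi(L)$.

For forward orbits we use the following result.

\begin{theorem}[\cite{Poo}, Theorem 1]\label{thm:poonen}
Let $\Phi\in\cO\langle X_1,\dots,X_N\rangle^N$ be congruent to the identity modulo $p^a$ for some $a>1/(p-1)$. Then there is $\Psi\in\cO\langle X_1,\dots,X_N,T\rangle^N$ with $\Psi(X,n)=\Phi^n(X)$ for all integers $n\geq0$.
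\end{theorem}

\begin{proposition}\label{prop:returns}
There is an integer $s\geq1$, and for each $e$ a constant $C_e$, with the following property. If $x\in\Pi(L)$ and $V$ is a hypersurface over $L$ of degree at most $e$, then $\{n\in\bZ:f^{sn}(x)\in V\}$ either equals $\bZ$ or has at most $C_e$ elements.
\end{proposition}

\begin{proof}
Consider the finite set of pairs consisting of a point of $\bP^N(\cO/p^4)$ with periodic reduction and a tangent vector at that point. By Lemma \ref{lemma:lattes}, $f$ permutes this set. Choose $s$ so that $f^s$ acts trivially. In standard affine charts, $\Pi(L)$ is a finite union of balls $y+p^2\cO^N$, and it suffices to treat one of them. The series
\[\Phi(X)=p^{-2}\left(f^s(y+p^2X)-y\right)\]
lies in $\cO\langle X\rangle^N$ and is congruent to $X$ modulo $p^2$. Take $\Psi$ as in Theorem \ref{thm:poonen}. The identity $\Phi(\Psi(X,n))=\Psi(X,n+1)$ extends by continuity to $n\in\bZ_p$, so $\Psi(X,n)=\Phi^n(X)$ for all $n\in\bZ$.

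Let $P_\gamma$ be the general polynomial of degree at most $e$, with coefficient vector $\gamma$, and write
\[P_\gamma\big(y+p^2\Psi(X,T)\big)=\sum_{j\geq0}b_j(\gamma,X)T^j.\]
The $b_j$ tend to $0$ in the Tate algebra $L\langle\gamma,X\rangle$. They generate a closed ideal, which is generated by $b_0,\dots,b_J$ for some $J$. By the open mapping theorem, $b_j=\sum_{i\leq J}e_{ji}b_i$ with $\|e_{ji}\|\to0$ as $j\to\infty$. Choose $C_e\geq J$ with $\|e_{ji}\|<1$ for all $j>C_e$. At any integral value of $(\gamma,X)$, either all the $b_j$ vanish, or $|b_j|<\max_{i\leq J}|b_i|$ for all $j>C_e$. In the latter case the series has at most $C_e$ zeros in $\bZ_p$ by Strassman's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DML}]
Let $f$ satisfy (A). Given $x$ and $V$ over $\bC$, embed a finitely generated field of definition in some $L$ over $K$. After discarding finitely many iterates, we have $x\in\Pi(L)$. Apply Proposition \ref{prop:returns} to the points $x,\dots,f^{s-1}(x)$ and to finitely many hypersurfaces cutting out $V$.
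\end{proof}

We turn to the Galois action on backward orbits. Recall that $c=2^NN!$.

\begin{proposition}\label{prop:galois}
For every $a\geq1$ there is an $m$ such that each $z\in\Gamma$ satisfies
\[f^m(z)\in\Pi(L)\qquad\text{or}\qquad[L(z):L(f^{2a}(z))]\geq2^a/c^2.\]
\end{proposition}

\begin{proof}
Choose $P\in E^N(\bar k)$ with $\pi(P)=\bar z$. The conjugates of $z$ over $L$ lie in one fiber of an iterate of $f$, so by Lemma \ref{lemma:lattes} at most $c$ of them have any given reduction. Thus the Galois orbits of $z$ and of $P$ both map onto that of $\bar z$ with fibers of size at most $c$. Hence $[L(z):L]$ and $[k(P):k]$ differ by a factor of at most $c$. The same holds for $f^{2a}(z)$ and $d^aP$, so
\begin{equation}\label{eq:compare}
[L(z):L(f^{2a}(z))]\geq c^{-2}\,[k(P):k(d^aP)].
\end{equation}

Let $k'/k$ be a finite extension over which $E[d^2]$ and all points of $\pi^{-1}(\bP^N(k))$ are rational. Its Frobenius has the form $\sigma=1+d^2u$ with $u\in\End(E)$. Since $z\in\Gamma$, the point $Q=(\sigma-1)P$ is killed by a power of $d$. For $n\geq1$,
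\[(\sigma^n-1)P=\sum_{i=1}^n\binom ni(d^2u)^{i-1}Q,\qquad\binom ni=\frac ni\binom{n-1}{i-1}.\]
For a prime $l\mid d$ and $i\geq2$, the number $d^{2(i-1)}/i$ lies in $l\bZ_l$. So the operator applied to $Q$ here is $n$ times a unit of $\End(E)\otimes\bZ_l$. It follows that $[k'(P):k']$ is the order of $Q$. In the same way, $[k'(d^aP):k']$ is the order of $d^aQ$.

If $d^aQ\neq0$, the ratio of these orders is at least $2^a$. Then
\[[k(P):k(d^aP)]\geq[k'(P):k'(d^aP)]\geq2^a,\]
and \eqref{eq:compare} gives the second alternative. If $d^aQ=0$, then $\bar f^{2a}(\bar z)\in\bP^N(k')$, and so $f^m(z)\in\Pi\cap\Gamma=\Pi(L)$ for $m=2a+|\bP^N(k')|$.
\end{proof}

We can now combine the two conditions.

\begin{proposition}\label{prop:depth}
Let $d\geq3$ and $f\in\cH$. For every $e$ there is an $m$ such that $f^m(V\cap\Gamma)\subseteq\Pi(L)$ for every hypersurface $V$ over $L$ of degree at most $e$.
\end{proposition}

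\begin{proof}
Otherwise, for each $n$ there are such a hypersurface $V_n$ and a point $z_n\in V_n\cap\Gamma$ with $f^n(z_n)\notin\Pi(L)$. Let $L^*\subset\bar L^*$ be the ultrapowers of $L\subset\bar L$ for a nonprincipal ultrafilter on the positive integers, and let $z=(z_n)\in\bP^N(\bar L^*)$. The degrees of the $V_n$ are bounded, so $z$ lies on a hypersurface over $L^*$. By Corollary \ref{cor:fields}, the degrees $[L^*(z):L^*(f^{2a}(z))]$ are bounded independently of $a$.

Fix $a$. By Proposition \ref{prop:galois}, for all large $n$ the point $z_n$ has at least $2^a/c^2$ distinct images under automorphisms of $\bar L$ fixing $L(f^{2a}(z_n))$. A sequence of such automorphisms defines an automorphism of $\bar L^*$ fixing $L^*(f^{2a}(z))$. Therefore $[L^*(z):L^*(f^{2a}(z))]\geq2^a/c^2$, which is a contradiction for large $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\in\cH$, and fix $L$ and $e$. We claim that $|V\cap\GO_f(x)|$ is bounded as $x$ ranges over $\bP^N(L)$ and $V$ over the hypersurfaces of degree at most $e$ defined over $L$. Here the grand orbit is taken in $\bP^N(\bar L)$.

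Replacing $x$ by an iterate, we may assume $x\in\Pi(L)$. Since $f$ is bijective on $\Pi$, we have $\GO_f(x)\cap\Pi=\{f^n(x):n\in\bZ\}$. Take $m$ as in Proposition \ref{prop:depth}, and let $W=f^m(V)$. This is a hypersurface over $L$ of degree at most $e'=ed^{m(N-1)}$. Since $\GO_f(x)\subseteq\Gamma$,
\[f^m\big(V\cap\GO_f(x)\big)\subseteq W\cap\{f^n(x):n\in\bZ\}.\]
Take $s$ as in Proposition \ref{prop:returns}, and let $y$ be one of $x,\dots,f^{s-1}(x)$. The set $\{f^{sn}(y):n\in\bZ\}$ either has at most $C_{e'}$ points on $W$ or is contained in $W$. In the second case it is finite, by Corollary \ref{cor:periodic} applied to its Zariski closure. Then $y$ is periodic, and Proposition \ref{prop:returns} applied to the hyperplanes through $y$ shows that $f^s(y)=y$. Altogether,
\[|V\cap\GO_f(x)|\leq d^{mN}\,s\,\max\{1,C_{e'}\},\]
which proves the claim.

For (i), enlarge $V$ to a hypersurface. Both $V$ and $x$ are defined over a finitely generated extension $K'$ of $K$, and all points of $\GO_f(x)$ are algebraic over $K'$. Embed $K'$ in some $L$ over $K$, extend the embedding to algebraic closures, and apply the claim. For (ii), the field $K_\fp$ has only finitely many extensions of degree at most $D$. Every extension of $K$ of degree at most $D$ embeds in their compositum $L$, and the claim for this one field gives the bound.
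\end{proof}

\end{document}
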